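\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\be}{\mathbf{e}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title{Positive metric entropy of composite symplectic Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Gong, Wang and Xue that the Dehn twists along two Lagrangian spheres meeting transversely at one point can be chosen so that $\tau_1^k\tau_2^\ell$ has positive metric entropy whenever $k\ell<0$. More generally, in every dimension, every Penner word in the twists of an $A_m$-configuration has positive metric entropy for an open and dense set of twist profiles. The proof rests on a general theorem about smooth area-preserving surface diffeomorphisms: the Lyapunov exponent is continuous at an ergodic nonuniformly hyperbolic map, unless its stable and unstable line fields can be matched symplectically along a pair of arcs.
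\end{abstract}

\maketitle
{\noindent \textbf{Mathematics Subject Classification:} 37D25; 37A35; 37J39; 53D20.}

\section{Introduction}

This paper is about the behavior of products of symplectic Dehn twists on sets of positive volume.

On a surface the picture is classical. Take two multicurves that fill the surface, and twist positively along one and negatively along the other. Penner \cite{Pe} showed that the resulting mapping class is pseudo-Anosov. When the twists are realized by horizontal and vertical shears, the product is a linked twist map. It preserves a cone field, and has a positive Lyapunov exponent almost everywhere on its support \cite{BE,Wo}.

Arnold \cite{Ar} and Seidel \cite{Se} defined Dehn twists along Lagrangian spheres of any dimension. Gong, Wang and Xue \cite{GWX} studied their products for an \emph{$A^d_m$-configuration}. This is a chain of Lagrangian $d$-spheres $S_1,\dots,S_m$ in which consecutive spheres meet transversely at one point and the other pairs are disjoint. They found an invariant surface carrying a linked twist map, and used it to obtain positive topological entropy and exponential growth of Floer cohomology. For $d\ge2$, the rotated copies of this surface fill a set of volume zero. Away from this set the cone argument breaks down, much as it does for the standard map \cite[Section~9]{GWX}. They posed the following conjecture.

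\begin{conj}[{\cite[Conjecture~1.7]{GWX}}]\label{conj}
For an $A_2^d$-configuration, the Dehn twists $\tau_1,\tau_2$ can be chosen so that $h_{vol}(\tau_1^k\tau_2^\ell)>0$ for all integers $k,\ell$ with $k\ell<0$.
\end{conj}

Here $h_{vol}$ is the metric entropy of the Liouville volume, normalized on the union of the supports of the twists. The sequel \cite{GWX2} extends the bounds on topological entropy to tree plumbings and K3 surfaces. To our knowledge Conjecture~\ref{conj} has remained open.

\subsection{Positive metric entropy}

We use the plumbing and the twists of \cite{GWX} without modification; see Section~\ref{sec:plumb}. Each twist $\tau_i$ is then determined by a function $r_i$ of one variable, its \emph{profile}. Let $\cP$ be the space of tuples $r=(r_1,\dots,r_m)$ of profiles, with the $C^\infty$ topology.

\begin{defi}
A \emph{Penner word} is a product of the letters $\tau_1^{-1},\tau_2,\tau_3^{-1},\tau_4,\dots$ in which each of these $m$ letters occurs, or the inverse of such a product.
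\end{defi}

\begin{thm}\label{main}
Let $M$ be a symplectic manifold containing an $A_m^d$-configuration, where $d,m\ge2$.
\begin{enumerate}
\item For each Penner word $\tau$, we have $h_{vol}(\tau)>0$ for all $r$ in an open and dense subset of $\cP$.
\item For all $r$ in a dense $G_\delta$ subset of $\cP$, every Penner word has positive metric entropy.
\end{enumerate}
In particular, Conjecture~\ref{conj} holds.
\end{thm}

The entropy comes from the linked twist map, whose hyperbolicity survives the loss of the cone field. The twists commute with an action of $\mathrm O(d)$ and preserve the norm $J$ of the angular momentum. The quotient of a level of $J$ is a surface. Let $\Lambda_J$ be the part of this surface on which the twists act. The linked twist map corresponds to $J=0$.

\begin{thm}\label{foli}
Let $\tau$ be a Penner word. For a dense set of $r\in\cP$ the following hold.
\begin{enumerate}
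\item As $J\to0$, the Lyapunov exponent of the map induced by $\tau$ on $\Lambda_J$ converges in measure to the exponent $\lambda>0$ of the linked twist map.
\item There are two $\tau$-invariant families of immersed Lagrangian submanifolds of $M$, each covering a set of positive volume, which project to the stable and to the unstable curves in the surfaces $\Lambda_J$.
\end{enumerate}
\end{thm}

The Lagrangian families of \cite[Theorem~1.4]{GWX} lie in the null set $\{J=0\}$.

\subsection{Continuity of the Lyapunov exponent on surfaces}

Both theorems follow from a result that has nothing to do with twists. Let $\Sigma$ be a closed surface with area form $\omega$ and area $\mu$. \emph{Area-preserving} will always mean preserving $\omega$. We write $\chi_f(x)\ge0$ for the upper Lyapunov exponent of such a diffeomorphism $f$, and $E^s,E^u$ for its Oseledets lines where $\chi_f>0$.

\begin{defi}\label{mirror}
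Let $\Omega$ be a set of Oseledets regular points with $\chi_f>0$. A \emph{mirror over $\Omega$} consists of two smooth immersed arcs $c^-(\sigma),c^+(\sigma)$ and a smooth family of linear symplectic maps
\[
\cR(\sigma):T_{c^-(\sigma)}\Sigma\to T_{c^+(\sigma)}\Sigma,\qquad \cR\,\dot c^-=\dot c^+,
\]
such that, for $\sigma$ in a set of positive length,
\[
c^\pm(\sigma)\in\Omega,\qquad \dot c^+(\sigma)\notin E^s,\qquad \cR(\sigma)E^u(c^-(\sigma))=E^s(c^+(\sigma)).
\]
An invariant set is \emph{mirror-free} if it has an invariant subset $\Omega$ of full measure over which there is no mirror.
\end{defi}

An area-preserving diffeomorphism conjugating $f$ to $f^{-1}$ produces mirrors. A mirror may thus be viewed as the trace, along one arc, of a symplectic time reversal.

\begin{thm}\label{cont}
Let $f$ be a $C^\infty$ area-preserving diffeomorphism of $\Sigma$. Let $\Lambda$ be a mirror-free invariant set of positive area on which $f$ is ergodic, with exponent $\lambda>0$. Let $g$ run through a sequence of area-preserving diffeomorphisms converging to $f$ in $C^\infty$, with invariant sets $\Lambda_g$ such that $\mu(\Lambda_g\triangle\Lambda)\to0$. Then
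\[
\int_{\Lambda_g}|\chi_g-\lambda|\,d\mu\longrightarrow0 .
\]
In particular, if $\Lambda=\Sigma$, the metric entropy is continuous at $f$.
\end{thm}

The perturbations are arbitrary. They may have homoclinic tangencies and elliptic islands. In the $C^1$ topology the situation is the opposite: by the theorem of Ma\~n\'e and Bochi \cite{Bo}, a map with positive integrated exponent is a continuity point only if it is Anosov.

\subsection{Relation to the standard map}

Positive entropy for maps like the standard map was obtained by adding noise at each step \cite{BXY}, and by perturbations that create a special chaotic island \cite{BT}. Recently OpenAI \cite{OA} proved it for the standard map itself at all large parameters, and Slijep\v cevi\'c \cite{Sl} made that proof effective. These two papers are the closest to ours, and we borrow three ideas from them.
\begin{itemize}
\item Two long expanding orbit segments rarely cancel each other. This is proved by comparing the segments at matched scales and nesting the resulting covers \cite{OA}. Section~\ref{sec:cancel} follows this scheme.
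\item Transverse families of contracted curves make losses of growth in the past and in the future nearly independent \cite{OA}.
\item The two facts combine into a quadratic inequality for the loss \cite{Sl}.
\end{itemize}

Those papers use a large parameter and the formula for the sine map. Neither is available here, and we do not use their results. We work near a general nonuniformly hyperbolic map and identify mirrors as the only obstruction to the first fact. We also replace their balance across scales by one product estimate for stopping times, which treats all scales at once (Lemma~\ref{L2}). Finally, we show that linked twist maps are typically mirror-free. The functions compared by a mirror are relatives of the templates of Tsujii and Zhang \cite{TZ}.

\subsection{Organization of the paper}

Section~\ref{sec:pre} recalls the twists and collects estimates along an orbit. In Section~\ref{sec:red} we reduce the twists to a smooth family of surface maps. In Section~\ref{sec:ent} we study the linked twist map, and deduce Theorems~\ref{main} and \ref{foli} from Theorem~\ref{cont} and Proposition~\ref{typical}. Theorem~\ref{cont} is proved in Sections~\ref{sec:cont} and \ref{sec:cancel}, and Proposition~\ref{typical} in Section~\ref{sec:typ}. Section~\ref{sec:rem} describes what is not covered. Appendix~\ref{app:pesin} lists the facts from Pesin theory that we use, and Appendix~\ref{app:der} proves a derivative estimate.

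\section{Preliminaries}\label{sec:pre}

\subsection{Symplectic Dehn twist and plumbing space}\label{sec:plumb}

Write
\[
T^*\bS^d=\{(x,v)\in\R^{d+1}\times\R^{d+1}: |x|=1,\ \langle x,v\rangle=0\}.
\]
Off the zero section, $G=|v|$ generates a Hamiltonian circle action. Fix small numbers $0<\epsilon<\epsilon_0$.

\begin{defi}
A \emph{profile} is a smooth function $r$ on $[0,\infty)$ such that $r-\pi$ vanishes to infinite order at $0$, $r'<0$ on $(0,\epsilon)$, and $r=0$ on $[\epsilon,\infty)$. The \emph{Dehn twist} with profile $r$ moves each point along the circle action for time $r(G)$, and is the antipodal map on the zero section.
\end{defi}

Near each of the two poles of $\bS^d$, let $q\in\R^d$ be geodesic normal coordinates and $p$ the conjugate momenta. Take $m$ copies $\{G_i<\epsilon_0\}$ of the disk bundle. Glue the north pole chart of each copy to the south pole chart of the next by $(q,p)\mapsto(-p,q)$. This is the plumbing $P^d$ of \cite[Section~3.2]{GWX}. By the Weinstein neighborhood theorem, any $A_m^d$-configuration has a neighborhood symplectomorphic to $P^d$ when $\epsilon_0$ is small \cite[Section~4]{GWX}. The twist $\tau_i$ acts on the $i$-th copy with profile $r_i$ and is the identity elsewhere.

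\subsection{Contracted directions and slopes}

Give $\Sigma$ a Riemannian metric with area form $\omega$. The area-preserving maps $g$ considered in any one argument form a bounded set in $C^\infty$, and the constants $c,C>0$ are uniform over this set. For $x\in\Sigma$ and $i,j\in\Z$ put
\[
a_i(x)=\log\|Dg^i(x)\|,\qquad a(i,j)=a_{j-i}(g^ix).
\]
A matrix in $\mathrm{SL}_2\R$ has the same norm as its inverse, so $a(\cdot,\cdot)$ is a pseudometric on $\Z$. Fix $H\ge1$ with $a(i,j)\le H|i-j|$. We write $\sS_n\varphi=\sum_{0\le i<n}\varphi\circ g^i$.

Let $s_i=s_i(x)$ be a unit vector most contracted by $Dg^i(x)$. For unit vectors put $\delta(u,v)=|\omega(u,v)|$; this is a metric on directions. The singular value decomposition gives
\begin{equation}\label{svd}
0\le |Dg^iv|-e^{a_i}\delta(v,s_i)\le e^{-a_i}\qquad(|v|=1).
\end{equation}
Since $|Dg^is_j|\le e^{a(i,j)-a_j}$, it follows that
\begin{equation}\label{angle}
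\delta(s_i,s_j)\le e^{a(i,j)-a_i-a_j}.
\end{equation}

For a tangent vector $t\ne0$, let $t^\perp$ be the vector orthogonal to $t$ with $\omega(t,t^\perp)=1$. Define $b_g(t)$ by
\[
Dg(t^\perp)=(Dg\,t)^\perp+b_g(t)\,Dg\,t .
\]
The function $b_g$ is smooth off the zero section and homogeneous of degree $-2$. It satisfies $b_{g'\circ g}(t)=b_g(t)+b_{g'}(Dg\,t)$. At a regular point of $f$ with $\chi_f>0$, the series
\[
\phi^\pm(t)=\lim_{n\to\infty}b_{f^{\pm n}}(t)=\sum_{i\ge0}b_{f^{\pm1}}(Df^{\pm i}t)
\]
converge for $t\notin E^s$ and for $t\notin E^u$ respectively. The vector $t^\perp-\phi^+(t)t$ spans $E^s$, and $t^\perp-\phi^-(t)t$ spans $E^u$. The linear symplectic maps taking $\dot c^-$ to $\dot c^+$ are given by $(\dot c^-)^\perp\mapsto(\dot c^+)^\perp-\Psi\dot c^+$ with $\Psi\in\R$. Hence a mirror is a pair of arcs together with a smooth function $\Psi$ such that
\begin{equation}\label{mireq}
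\phi^+(\dot c^+(\sigma))-\phi^-(\dot c^-(\sigma))=\Psi(\sigma)
\end{equation}
on a set of positive length where $c^\pm\in\Omega$, $\dot c^+\notin E^s$ and $\dot c^-\notin E^u$.

\subsection{Good times}

Fix $\lambda>0$ and an integer $q\ge1$, and put $\gamma=\lambda/100$. Consider a vector $t\neq0$ at $x$ during the times $0,\dots,n$, and let $l_i=\log|Dg^it|$.

\begin{defi}
A time $j$ is \emph{good} if for all $i,i'\in[0,n]$
\begin{align}
|l_i-l_j-\lambda(i-j)|&\le\gamma|i-j|+2qH,\label{good1}\\
a(i,i')&\le\lambda|i-i'|+\gamma\max(|i-j|,|i'-j|)+2qH.\label{good2}
\end{align}
\end{defi}

The next lemma is a form of the Pliss lemma.

\begin{lem}\label{pliss}
Let $\Theta\ge(a_q/q-\lambda)_+$ be a function. Suppose that $l_n-l_0\ge(\lambda-\beta)n$ and $\sS_n\Theta(x)\le\beta n$. Then all but $C(\beta n+qH)/\gamma$ of the times $j\in[0,n)$ are good and satisfy $\Theta(g^jx)\le\gamma$. Here $C$ is absolute.
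\end{lem}

\begin{proof}
Cut $[i,i']$ into blocks of length $q$ and average over the $q$ offsets. This gives
\begin{equation}\label{subadd}
a(i,i')\le\lambda(i'-i)+\sum_{i\le u<i'}\Theta(g^ux)+2qH\qquad(i\le i').
\end{equation}
So $D_i=\lambda i+\sS_i\Theta(x)-(l_i-l_0)$ stays within $2qH$ of its running maximum $\bar D_i$. Give each $u\in[0,n)$ the mass $\bar D_{u+1}-\bar D_u+\Theta(g^ux)\ge0$. The total mass is at most $3\beta n+2qH$. By the Hardy--Littlewood inequality, for all but the stated number of $j$, each interval $[j-R,j+R]$ has mass at most $\gamma(2R+1)/3$. For these $j$, the definition of $D_i$ gives \eqref{good1}, inequality \eqref{subadd} gives \eqref{good2}, and $R=0$ gives the bound on $\Theta$.
\end{proof}

We need to control higher derivatives near an orbit. The following estimate is proved in Appendix~\ref{app:der}.

\begin{lem}\label{deriv}
Let $F_0,\dots,F_{n-1}$ be maps from the unit ball of a Euclidean space into that space, fixing $0$ and uniformly bounded in each $C^k$ norm. Put $F_{i,j}=F_{j-1}\circ\dots\circ F_i$. Let $0\le\gamma\le\lambda/100$ and $K\ge1$, and let $w$ be a linear map into the space. Suppose that for $0\le i\le j\le n$
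\[
\|DF_{i,j}(0)\|\le Ke^{\lambda(j-i)+\gamma(n-i)},\qquad
\|DF_{0,j}(0)w\|\le cK^{-1}e^{-(\lambda-\gamma)(n-j)} .
\]
Then $z_j(\sigma)=F_{0,j}(w\sigma)$ is defined for $|\sigma|\le1$, and
\[
\|D^kz_j\|\le C_ke^{-k(\lambda-2\gamma)(n-j)}\qquad(k\ge1).
\]
The constants $c,C_k>0$ depend only on $\lambda$ and the bounds on the $F_i$.
\end{lem}

\begin{lem}\label{arcs}
Let $\Gamma$ belong to a compact family of smooth immersed arcs, and let $j$ be a good time for $t=\dot\Gamma(\theta_*)$. Given $\eta>0$, there is $\kappa>0$ such that, if $\ell|Dg^jt|\le\kappa$, the arcs $z_i(\sigma)=g^i\Gamma(\theta_*+\ell\sigma)$ satisfy, in charts,
\[
|z_i^{(k)}(\sigma)|\le C_ke^{-k(\lambda-2\gamma)(j-i)},\qquad |\dot z_i(\sigma)-\dot z_i(0)|\le\eta|\dot z_i(0)|
\]
for $k\ge1$, $|\sigma|\le1$ and $0\le i\le j$. The constants depend on $q$, but not on $j$ or $n$.
\end{lem}

\begin{proof}
Use charts centered along the orbit, the first of which straightens $\Gamma$. By \eqref{good1} and \eqref{good2}, Lemma~\ref{deriv} applies up to time $j$ when $\ell|Dg^jt|$ equals a small constant. In that case $|\dot z_i(0)|\ge ce^{-(\lambda+\gamma)(j-i)}$, so $|\ddot z_i|\le C|\dot z_i(0)|$. Decreasing $\ell$ by a fixed factor turns this last $C$ into $\eta$.
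\end{proof}

\section{Reduction by the rotation group}\label{sec:red}

In this section we show that the reduced maps form a smooth family up to and including the singular level $J=0$.

The group $\mathrm O(d)$ acts on the first $d$ components $x',v'$ of $x$ and $v$. The action is compatible with the gluing and commutes with the twists. Its moment map $x'\wedge v'$ equals $q\wedge p$ in the pole charts and is preserved by the twists. Put $J=|x'\wedge v'|$. Let $\Sigma_J$ be the quotient of a level of $J$, and let $\Lambda_J\subset\Sigma_J$ be the image of $\bigcup_i\{G_i<\epsilon\}$.

We regard $P^1\subset P^2\subset P^d$ as submanifolds, and put $L=x_1v_2-x_2v_1$ on $P^2$. Each $\mathrm O(d)$-orbit meets $\{L\ge0\}\subset P^2$ in exactly one $\mathrm{SO}(2)$-orbit. Thus
\[
P^d/\mathrm O(d)=\{L\ge0\}/\mathrm{SO}(2),\qquad \Sigma_J=\{L=J\}/\mathrm{SO}(2).
\]
The circle acts freely on $P^2$ except at the $m+1$ poles. So $\Sigma_J$ carries a reduced area form. The map $P^1\to\Sigma_0$ is a double cover branched at the poles, and is a local symplectomorphism elsewhere.

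\begin{prop}\label{reduce}
Let $\tau$ be a word in the twists. For small $J\ge0$, a neighborhood of $\overline{\Lambda_J}$ in $\Sigma_J$ can be identified, preserving area, with a subset of a fixed closed surface $\Sigma$, so that the following hold.
\begin{enumerate}
\item The map $f_{r,J}$ induced by $\tau$, extended by the identity, is a smooth diffeomorphism of $\Sigma$. It depends continuously on $(r,J)$ in the $C^\infty$ topology.
\item $\mu(\Lambda_J\triangle\Lambda_0)\to0$ as $J\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
Away from the poles, $\{L\ge0\}/\mathrm{SO}(2)$ is a smooth $3$-manifold with boundary. On it $J$ is a submersion, and the fiberwise area form and the induced twists are smooth. We extend this structure over the poles.

At a pole choose linear symplectic coordinates $z=(z_1,z_2)\in\C^2$ in which the circle acts with weights $1$ and $-1$, and $2L=|z_1|^2-|z_2|^2$. Each orbit in $\{L=J\}$ contains exactly one point of the form
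\[
z=\big(\sqrt{2J+|\zeta|^2},\ \zeta\big),\qquad\text{where }\zeta=z_1z_2/|z_1|\text{ for }z\neq0 .
\]
We declare $(J,\zeta)$ to be a chart. It is compatible with the smooth structure away from the pole. Since the first coordinate above is real, the reduced form is the standard area form in $\zeta$.

In the normal charts at the two poles of $S_i$, the twist $\tau_i$ is $z\mapsto-z+\mathcal E(z)$. The error $\mathcal E$ vanishes to infinite order at $0$, because $r_i-\pi$ does. We have $\zeta(-z)=\zeta(z)$. On $\{L\ge0\}$ we have $|z|\le\sqrt2|z_1|$, so each derivative of the chart, and of the section above, is bounded by a power of $|z|^{-1}$. Consequently the induced map differs from $(J,\zeta)\mapsto(J,\zeta)$ by a term all of whose derivatives tend to zero at the pole faster than any power of $|z|$. It is therefore smooth. These bounds are uniform on bounded sets of profiles, which gives continuity in $r$. The two normal charts at a plumbing point differ by multiplication by $\sqrt{-1}$, which only changes the sign of $\zeta$.

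Now take a compact subsurface of $\Sigma_0$ containing $\overline{\Lambda_0}$ in its interior, and a collar of it on which $J$ is the normal coordinate. For small $J$ the collar contains $\overline{\Lambda_J}$. Every $2$-form on the open surface $\Sigma_0$ is exact, so Moser's argument lets us choose the collar with area form independent of $J$. Capping off the subsurface gives $\Sigma$. Finally, (2) holds because the levels $\{G_i=\epsilon\}$ have zero area in $\Sigma_0$.
\end{proof}

\section{Metric entropy of composite Dehn twists}\label{sec:ent}

Inverting a word changes neither its entropy nor the existence of mirrors. We therefore consider only words in $\tau_1^{-1},\tau_2,\tau_3^{-1},\dots$

\subsection{Hyperbolicity and ergodicity of the subsystem}

Let $X\subset P^1$ be the union of the annuli
\[
A_i=\{G_i<\epsilon\}=\{(\theta,I):\theta\in\R/2\pi\Z,\ |I|<\epsilon\}.
\]
On $A_i$ we have $\tau_i(\theta,I)=(\theta+r_i(I),I)$, where $r_i(-I)=2\pi-r_i(I)$. The gluing maps are quarter turns. So $P^1$ is a translation surface in which the odd annuli are horizontal and the even ones are vertical. On its own annulus, the derivative of a letter is
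\begin{equation}\label{shears}
D\tau_i^{-1}=\begin{pmatrix}1&|r_i'|\\0&1\end{pmatrix}\quad(i\text{ odd}),\qquad
D\tau_i=\begin{pmatrix}1&0\\|r_i'|&1\end{pmatrix}\quad(i\text{ even}).
\end{equation}

The next proposition is the analogue for $X$ of known results on linked twist maps \cite{BE,Pr,Wo}; see also \cite[Theorem~5.1]{GWX}. We include a proof because we need all Penner words, and ergodicity.

\begin{prop}\label{ergodic}
For every $r\in\cP$, the restriction $f$ of a Penner word to $X$ is ergodic and has exponent $\lambda>0$. Almost everywhere, $E^u$ has finite positive slope and $E^s$ has finite negative slope.
\end{prop}

\begin{proof}
Write $f=T_s\circ\dots\circ T_1$, where the letter $T_u$ has annulus $A_{i(u)}$. Put $O_u=(T_{u-1}\cdots T_1)^{-1}A_{i(u)}$. These open sets cover $X$: a point outside all of them is moved by no letter, and hence lies in no annulus.

Discard the null set of orbits on which some letter acts at a point with $r_i(I)\in\pi\mathbb Q$. Suppose that a remaining forward orbit is acted on by letters of one parity only. Then it stays on a circle in one annulus $A_i$, where it is rotated irrationally. At some moment it must lie in a neighboring annulus just as the corresponding letter is applied, a contradiction. So for almost every $x$ some $Df^n(x)$ has positive entries.

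A nonnegative matrix $A\in\mathrm{SL}_2\R$ multiplies the function $v_1v_2$ on the positive quadrant by at least $1+2A_{12}A_{21}$. Birkhoff's theorem for the maps $f^n$ now shows that $\chi_f>0$ almost everywhere. The quadrant is invariant and eventually mapped into its interior, so it contains $E^u$ in its interior. The same argument for $f^{-1}$ locates $E^s$.

Take a typical $x$ and a small local unstable curve $W^u(x)$. All its forward images have positive slope everywhere. At almost every point of the curve, both components of the iterated tangent vector are nondecreasing in absolute value. Both tend to infinity, since the slope of $E^u$ is recurrent. So for large $n$, each of the two halves of $f^nW^u(x)$ has horizontal and vertical variation greater than $2\epsilon$. The same holds for backward images of local stable curves, with negative slope.

Let $x,y\in O_u$ be typical, and put $T=T_{u-1}\cdots T_1$. Choose large $n,n'$ with $f^nx,f^{-n'}y\in O_u$. Then $Tf^nW^u(x)$ and $T_uTf^{-n'}W^s(y)$ each contain an arc joining the two boundary circles of $A_{i(u)}$. The image of the first arc under $T_u$ has positive slope and winds more than once around the annulus. The second arc has negative slope, so they meet transversely. By fact (P3) of Appendix~\ref{app:pesin}, $O_u$ lies modulo null sets in one ergodic component. Since $X$ is connected, $f$ is ergodic.
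\end{proof}

\subsection{Proofs of Theorems~\ref{main} and \ref{foli}}

We postpone the proof of the following proposition to Section~\ref{sec:typ}.

\begin{prop}\label{typical}
Every neighborhood of a point of $\cP$ carries a probability measure, varying only $r_1$, for which almost surely $X$ is mirror-free for all Penner words.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\tau$ be a Penner word, and let $r$ be such that $X$ is mirror-free. The map $X\to\Lambda_0$ is a local symplectomorphism off a finite invariant set. So $f_{r,0}$ is ergodic on $\Lambda_0$, with the same exponent $\lambda$. A mirror in $\Lambda_0$ would lift to $X$ near a density point of its parameter set, so $\Lambda_0$ is mirror-free. Theorem~\ref{cont} and Proposition~\ref{reduce} give
\begin{equation}\label{conv}
\int_{\Lambda_J}|\chi_{f_{\tilde r,J}}-\lambda|\,d\mu\longrightarrow0\qquad\text{as }(\tilde r,J)\to(r,0).
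\end{equation}
Thus for all $\tilde r$ near $r$ and all small $J$, the exponent of $f_{\tilde r,J}$ is positive on a set of positive area.

Over $\{J>0\}$ the quotient map from $P^d$ is a proper submersion. By Fubini's theorem, the preimage of the union of these sets has positive volume. At its points the largest exponent of $\tau$ is at least that of the reduced map. Pesin's formula gives $h_{vol}(\tau)>0$ for all $\tilde r$ near $r$.

Hence the interior of $\{r:h_{vol}(\tau)>0\}$ contains the dense set provided by Proposition~\ref{typical}. That set does not depend on $\tau$, and there are countably many words. This proves (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{foli}]
Part (1) is contained in \eqref{conv}. For (2), let $J_k$ be the norm of the angular momentum of $\mathrm O(k)\subset\mathrm O(d)$. The functions $J_2,\dots,J_d=J$ are preserved by $\tau$, Poisson commute, and are smooth and independent on an invariant open set of full measure. In that set a joint level is coisotropic of dimension $d+1$, and its characteristics are tangent to $\mathrm O(d)$-orbits. The flows of $\mathrm O(d)$-invariant Hamiltonians preserve the level, and their vector fields project onto $T\Sigma_J$. So the level projects to $\Sigma_J$ by a submersion whose kernel is the characteristic distribution. The preimage of any curve is then Lagrangian. Take the preimages of the global stable and unstable curves.
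\end{proof}

\section{Continuity of the Lyapunov exponent}\label{sec:cont}

In this section we prove Theorem~\ref{cont}. We rescale so that $\mu(\Lambda)=1$.

\subsection{Proof of Theorem~\ref{cont}}

For $p\le N\le\infty$ and $\beta>0$, define
\begin{align*}
Z(p,N)&=\{x\in\Lambda_g: a_n(x)<\lambda n/2\text{ for some }n\in[p,N]\},\\
B^\pm_\beta(p,N)&=\{x\in\Lambda_g: |a_{\pm n}(x)-\lambda n|>\beta n\text{ for some }n\in[p,N]\}.
\end{align*}
We let the horizon $N=N_g\to\infty$ depend on $g$ in an arbitrary way. For sets $A(p)$ that depend on $g$ and decrease with $p$, put
\[
[A]=\lim_{p\to\infty}\limsup_{g\to f}\mu(A(p)).
\]
We abbreviate $Z_N=Z(\cdot,N)$ and $B^\pm_\beta=B^\pm_\beta(\cdot,N)$. In the three lemmas below, $C$ may depend on $\beta$. It does not depend on the horizons, and it is unchanged if we pass to a subsequence.

\begin{lem}\label{L1}
For every $\beta>0$ we have $[B_\beta^\pm]\le C[Z_N]$.
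\end{lem}

\begin{lem}\label{L2}
For $\beta\le\lambda/100$ we have $[B_\beta^+\cap B_\beta^-]\le C[B^+_{\beta/4}][B^-_{\beta/4}]$.
\end{lem}

\begin{lem}\label{L3}
For small $\beta$, depending only on $\lambda$ and $H$, we have $[Z_{N+1}]\le C[B_\beta^+\cap B_\beta^-]$.
\end{lem}

Only the last lemma uses the absence of mirrors. We first finish the proof of the theorem.

\begin{proof}[Proof of Theorem~\ref{cont}]
The three lemmas give
\[
[Z_{N+1}]\le C_*[Z_N]^2 .
\]
Fix $\eta<1/(2C_*)$. Choose $p_0$ so that, for the map $f$, the points of $\Lambda$ with $a_n\le\lambda n/2$ for some $n\ge p_0$ have measure less than $\eta/2$. Then $\limsup_g\mu(Z(p_0,p))\le\eta/2$ for each fixed $p$.

Suppose that $\mu(Z(p_0,\infty))>\eta$ along a subsequence. Let $N_g$ be the last $N$ with $\mu(Z(p_0,N))\le\eta$. Then $N_g\to\infty$ and $[Z_N]\le\eta$. Since
\[
Z(p_0,N+1)\subset Z(p_0,p)\cup Z(p,N+1),
\]
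we have $[Z_{N+1}]\ge\eta/2$. So $\eta/2\le C_*\eta^2$, a contradiction.

As $\eta$ is arbitrary, $[Z_\infty]=0$. Lemma~\ref{L1} with $N=\infty$ shows that the set of $x\in\Lambda_g$ with $|\chi_g(x)-\lambda|>\beta$ has measure tending to zero, for each $\beta>0$. The exponents are bounded, so they converge in $L^1$. The statement on entropy follows from Pesin's formula.
\end{proof}

\subsection{Proof of Lemma~\ref{L1}}

Fix a large $p$, and put $\zeta=a_{p+1}-a_p\circ g$ and $Z=Z(p,N)$. Let $y=gx\in\Lambda_g\setminus Z$ and $p\le n\le N$. By \eqref{svd},
\[
a_{n+1}(x)-a_n(y)=\log|Dg^{-1}s_n(y)|+O(e^{-\lambda n}).
\]
Summing \eqref{angle} over consecutive times gives $\delta(s_n(y),s_p(y))=O(e^{-\lambda p})$. So the left side equals $\zeta(x)+O(e^{-\lambda p})$. For any $x$ and $n$ it is bounded by $H$. Telescoping, we obtain on $\Lambda_g$, for $n\le N$,
\[
|a_n-\sS_n\zeta|\le 2H\,\sS_n(1_Z\circ g)+Cne^{-\lambda p}+2Hp .
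\]
For any $q$, the sums $\sS_n\zeta$ and $\sS_n(\sS_q\zeta/q)$ differ by at most $2qH$. Therefore $|a_n-\lambda n|\le\sS_n\varphi+2H(p+q)$, where
\[
\varphi=2H\,1_Z\circ g+|\sS_q\zeta/q-\lambda|+Ce^{-\lambda p}.
\]
Recall that $a_{-n}=a_n\circ g^{-n}$. If $p'$ is large, each point of $B_\beta^\pm(p',N)$ has a forward or backward Birkhoff average of $\varphi$ above $\beta/2$. The maximal ergodic theorem gives
\[
[B_\beta^\pm]\le\frac2\beta\limsup_{g\to f}\int_{\Lambda_g}\varphi\,d\mu .
\]
Let $\lambda_p$ be the mean over $\Lambda$ of the function $\zeta$ associated with $f$. By ergodicity, the contribution of the middle term of $\varphi$ tends to $|\lambda_p-\lambda|$ as $q\to\infty$. As $p\to\infty$, this function $\zeta$ tends boundedly and almost everywhere to $-\log\|Df|_{E^s}\|$, so $\lambda_p\to\lambda$. We conclude that $[B_\beta^\pm]\le4H[Z_N]/\beta$. \qed

\subsection{Proof of Lemma~\ref{L2}}

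A forward orbit is regular until the first time that witnesses its membership in $B^+_\beta$. We use this to show that $B^+_\beta$ is essentially a union of vertical strips. In the same way, $B^-_\beta$ is essentially a union of horizontal strips.

Fix $\eta>0$. Choose a compact $\cK\subset\Lambda$ with $\mu(\cK)>1-\eta$ on which $E^s,E^u$ are continuous and, for the map $f$, $a_{\pm n}/n\to\lambda$ uniformly. At each point of $\cK$ take a centered Darboux chart in which $E^u$ is horizontal and $E^s$ is vertical at the origin. These charts can be chosen with uniform bounds. A \emph{box} is a square $Q=[-\rho,\rho]^2$ in such a chart, and $2Q$ is its double. We choose in order a small $R$, a bound $\rho\ll R$, a large $p$, and $g$ close to $f$. Constants $C_\cK$, and the constants implicit in $O(\cdot)$, may depend on $\cK$ but not on these choices.

\smallskip
\noindent\emph{Step 1: strips.}
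Let $x\in B_\beta^+(p,N)\cap\cK\cap Q$, and let $n=n(x)\ge p$ be the first witness. Then
\[
|a_i(x)-\lambda i|\le\beta i+C_\cK\qquad(0\le i\le n).
\]
By \eqref{angle}, $\delta(s_i,s_n)\le C_\cK e^{-2(\lambda-\beta)i}$. Hence $s_n$ is as close to vertical as we wish, and by \eqref{svd}, $|Dg^is_n|\le C_\cK e^{-(\lambda-3\beta)i}$. Let $\be$ be the horizontal coordinate vector. The frames
\[
P_i=\big(e^{-\lambda i}Dg^i(x)\be,\ e^{\lambda i}Dg^i(x)s_n\big)
\]
have constant determinant, so $\|P_i^{\pm1}\|\le C_\cK e^{3\beta i}$.

Read $g$ in charts centered at the points $g^ix$, using the translated box chart for $i=0$ and exponential charts for $i\ge1$. At time $i$, cut off the nonlinear part without changing it on the ball of radius $3Re^{-\lambda i/2}$. This gives maps of $\R^2$ whose derivatives are within $O(Re^{-\lambda i/2})$ of their linear parts. We call their orbits \emph{modified orbits}. In the frames $P_i$, the difference of two modified orbits, or a tangent vector along one, solves
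\[
z_{i+1}=\big(\mathrm{diag}(e^\lambda,e^{-\lambda})+E_i\big)z_i,\qquad \|E_i\|=O(Re^{-\lambda i/3}).
\]
Gronwall's inequality and variation of constants, applied forward and backward, give the following for $0\le i\le n$.
\begin{itemize}
\item[(a)] If $z_0=(1,0)$, then $z_i=e^{\lambda i}\big(1+O(R),\,O(Re^{-\lambda i/3})\big)$.
\item[(b)] If $z_n=(0,e^{-\lambda n})$, then $z_i=e^{-\lambda i}\big(O(R),\,1+O(R)\big)$.
\end{itemize}

By (a), the distance between two points of a horizontal line is multiplied at time $i$ by $(1+O(R))|Dg^i(x)\be|$. Also, each horizontal line has exactly one point whose first $P_n$-coordinate at time $n$ vanishes. By (b), these points form a $\frac1{10}$-Lipschitz graph through $x$ over the vertical axis. The modified orbits of the points of this graph in $2Q$ stay within $C_\cK\rho e^{-(\lambda-3\beta)i}\le\frac1{10}Re^{-\lambda i/2}$ of $g^ix$. Put
\begin{align*}
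D(x,R)&=\{y\in2Q:\mathrm{dist}(g^iy,g^ix)\le Re^{-\lambda i/2}\text{ for }1\le i\le n\},\\
w(x)&=R\min_{1\le i\le n}e^{-\lambda i/2}/|Dg^i(x)\be| .
\end{align*}
For large $p$ we have $w(x)\le\rho/10$. Then $D(x,R)$ contains the strip of horizontal half-width $w(x)/2$ about the graph, across the full height of $2Q$. In particular $\mu(D(x,R))\ge4\rho w(x)$. The set $D(x,2R)$ lies in the strip of half-width $3w(x)$.

At $y\in D(x,R)$, the map $Dg^n(y)$ expands $\be$ by a factor comparable to $|Dg^n(x)\be|$, by (a). It contracts a nearly vertical vector, by (b). So $|a_n(y)-a_n(x)|\le C_\cK$, and for large $p$
\begin{equation}\label{witness}
|a_n(y)-\lambda n|>\beta n/2\qquad\text{for all }y\in D(x,R).
\end{equation}

\smallskip
\noindent\emph{Step 2: the product estimate in a box.}
Select a maximal disjoint family of sets $D(x_\alpha,R)$, taking the points in order of increasing $n(x)$. Let $\hat B^+$ be their union. Every $D(x,R)$ meets some $D(x_\alpha,R)$ with $n(x_\alpha)\le n(x)$, and then $x\in D(x_\alpha,2R)$. So $B_\beta^+\cap\cK\cap Q$ is covered by nearly vertical strips of half-widths $3w_\alpha$, with $4\rho\sum w_\alpha\le\mu(\hat B^+)$.

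The same construction for $g^{-1}$ gives nearly horizontal strips and a set $\hat B^-$. A strip of the first kind and one of the second, with half-widths $3w$ and $3w'$, meet in area at most $40ww'$. Hence
\begin{equation}\label{box}
\mu(B_\beta^+\cap B_\beta^-\cap\cK\cap Q)\le10\,\mu(\hat B^+)\,\mu(\hat B^-)/\mu(Q).
\end{equation}
The constant here does not depend on $\cK$.

\smallskip
\noindent\emph{Step 3: summing over boxes.}
By the theorems of Lebesgue and Vitali, there are finitely many disjoint small boxes that cover $\cK$ up to measure $\eta$ and satisfy $\mu(2Q\setminus\Lambda)\le\eta\mu(Q)$. Fix them, and fix an integer $T$. Moving a point fewer than $T$ steps along its orbit changes $a_{\pm n}$ by at most $2HT$. So by \eqref{witness}, for large $p$ and $0\le u<T$, the set $g^u(\hat B^\pm\cap\Lambda_g)$ lies in $B^\pm_{\beta/4}(p,N)$. Therefore
\[
\mu(\hat B^\pm\cap\Lambda_g)\le\int_{B^\pm_{\beta/4}(p,N)}\frac1T\sum_{u=0}^{T-1}1_{2Q}\circ g^{-u}\,d\mu .
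\]
Let $g\to f$, then $p\to\infty$, then $T\to\infty$. By ergodicity, the integrand for $f$ tends to $\mu(2Q\cap\Lambda)$ in $L^1(\Lambda)$. So the upper limit of $\mu(\hat B^\pm)$ is at most $(4[B^\pm_{\beta/4}]+\eta)\mu(Q)$. Summing \eqref{box} over the boxes gives
\[
[B_\beta^+\cap B_\beta^-]\le2\eta+10\mu(\Sigma)\big(4[B^+_{\beta/4}]+\eta\big)\big(4[B^-_{\beta/4}]+\eta\big).
\]
Now let $\eta\to0$. \qed

\subsection{Proof of Lemma~\ref{L3}}

Let $\Omega\subset\Lambda$ be an invariant set of full measure with no mirror over it. For an integer $q$ and a set $U\subset\Sigma$, put
\[
\Theta=(a_q/q-\lambda)_++(a_{-q}/q-\lambda)_++\lambda1_{\Sigma\setminus U}.
\]
For $\beta_0>0$, let $V_n$ be the set of $x\in\Sigma$ at which some unit vector $v$ satisfies
\[
|Dg^nv|,\ |Dg^{-n}v|\le e^{-(\lambda-\beta_0)n},\qquad\text{and}\qquad\sum_{|i|\le n}\Theta(g^ix)\le\beta_0n .
\]
At such a point the future undoes the expansion of the past. We prove the following in Section~\ref{sec:cancel}.

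\begin{prop}\label{cancel}
There is $\beta_0>0$, depending only on $\lambda$ and $H$, with the following property. For every $q$ and every compact $\cK\subset\Omega$, there are a neighborhood $U$ of $\cK$ and $c,C>0$ such that $\mu(V_n)\le Ce^{-cn}$ for all $n$ and all $g$ close enough to $f$.
\end{prop}

Fix $\eta>0$. Choose $q$ and $\cK$ so that $\limsup_g\int_{\Lambda_g}\Theta\,d\mu\le\eta$, with $U$ given by the proposition. Fix $p$ and put $Y=B_\beta^+(p,N)\cap B^-_\beta(p,N)$. Let $p'$ be large compared with $p$.

Consider $x\in Z(p',N+1)$ such that all forward Birkhoff averages of $1_Y+\Theta$ are at most $\beta$. Take $n\in[p',N+1]$ with $a(0,n)<\lambda n/2$. Let $u$ be the first time in $[0,n]$ with $g^ux\notin B_\beta^+(p,N)$, or $u=n$ if there is none. Let $u'$ be the last time in $[0,u]$ with $g^{u'}x\notin B^-_\beta(p,N)$, or $u'=0$ if there is none. Strictly between $u'$ and $u$ the orbit lies in $Y$, so $u-u'\le\beta n+1$. The growth is regular forward from $u$ and backward from $u'$. Hence
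\begin{equation}\label{arms}
\big|a(u,i)-\lambda|i-u|\big|\le C_1\beta n\qquad(0\le i\le n),
\end{equation}
where $C_1$ depends only on $H$.

The triangle inequality gives $|a(u,0)-a(u,n)|<\lambda n/2$. So for small $\beta$ both $u$ and $n-u$ exceed $k=\lfloor n/5\rfloor$. Apply \eqref{angle} and \eqref{arms} at the point $g^ux$. We get
\begin{gather*}
\delta(s_{-u},s_{n-u})\le e^{-\lambda n/2+2C_1\beta n},\\
\delta(s_k,s_{n-u})+\delta(s_{-k},s_{-u})\le Ce^{-2\lambda k+2C_1\beta n},
\end{gather*}
the second line by summing over consecutive times. Thus $\delta(s_k,s_{-k})\le Ce^{-2\lambda k+2C_1\beta n}$. By \eqref{svd}, $|Dg^{\pm k}s_k|\le Ce^{-\lambda k+3C_1\beta n}$. If $\beta$ is small compared with $\beta_0$, this says that $g^ux\in V_k$.

The maximal ergodic theorem bounds the set of $x$ that we excluded. Therefore
\[
\mu(Z(p',N+1))\le\frac1\beta\Big(\mu(Y)+\int_{\Lambda_g}\Theta\,d\mu\Big)+\sum_{n\ge p'}(n+1)\,\mu(V_{\lfloor n/5\rfloor}).
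\]
Let $g\to f$, $p'\to\infty$, $p\to\infty$ and $\eta\to0$, in this order. \qed

\section{Cancellations and mirrors}\label{sec:cancel}

In this section we prove Proposition~\ref{cancel}. If cancellations filled a definite part of an arc at some scale, then rescaling the arc would produce a mirror.

Cover $\Sigma$ by finitely many coordinate squares. At $x\in V_n$, one of the two coordinate vectors $t$ has $|\omega(t,v)|\ge c$. Then $v$ is proportional to a vector $t^\perp-\phi t$ of bounded length, and
\[
Dg^{\pm n}(t^\perp-\phi t)=(Dg^{\pm n}t)^\perp+(b_{g^{\pm n}}(t)-\phi)Dg^{\pm n}t .
\]
The two terms on the right are orthogonal. It follows that
\begin{equation}\label{Vline}
|Dg^{\pm n}t|\ge ce^{(\lambda-\beta_0)n},\qquad|b_{g^n}(t)-b_{g^{-n}}(t)|\le Ce^{-2(\lambda-\beta_0)n}.
\end{equation}
Let $\Gamma:[0,1]\to\Sigma$ be a coordinate segment. Let $E$ be the set of $\theta$ such that $\Gamma(\theta)\in V_n$ and \eqref{Vline} holds for $t=\dot\Gamma(\theta)$. By Fubini's theorem, it suffices to show that $E$ has length at most $Ce^{-cn}$ for large $n$.

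A \emph{level} is an integer $k$ with $e^{\lambda n/4}\le2^k\le e^{\lambda n/2}$. For $\theta\in E$, let $j^\pm$ be the first time at which $|Dg^{\pm j}t|\ge2^k$. Both $j^\pm$ and $n-j^\pm$ tend to infinity with $n$. Let $E_k$ be the set of $\theta\in E$ for which $j^\pm$ are good times for $g^{\pm1}$ and $g^{\pm j^\pm}\Gamma(\theta)\in U$. A given time serves as $j^+$, or as $j^-$, for at most $1+H/\log2$ levels. By Lemma~\ref{pliss} we can fix $\beta_0<\lambda/4$, depending only on $\lambda$ and $H$, so that for large $n$ each $\theta\in E$ lies in $E_k$ for at least half of the levels.

Choose $k_0$, depending on $q$, so that Lemma~\ref{arcs} applies at the times $j^\pm$ with $\ell=2^{-k-k_0}$ and $\eta=1/2$.

\begin{lem}\label{porous}
There are a neighborhood $U$ of $\cK$ and an integer $T$ such that the following holds for large $n$ and $g$ close to $f$. For every level $k$ and every dyadic interval $\Delta$ of length $\ell=2^{-k-k_0}$, the set $E_k$ meets at most $1/16$ of the dyadic subintervals of $\Delta$ of length $2^{-T}\ell$.
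\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples in which $g\to f$, $n\to\infty$, $T\to\infty$, and $U$ shrinks to $\cK$. All constants below are uniform along it.

Pick $\theta_*\in E_k\cap\Delta$, with times $j^\pm$. For $|\sigma|\le1$ put
\[
z_i(\sigma)=g^i\Gamma(\theta_*+\ell\sigma),\qquad c^\pm=z_{\pm j^\pm},\qquad
\Psi=b_{g^{-j^-}}(\dot z_0)-b_{g^{j^+}}(\dot z_0).
\]
By Lemma~\ref{arcs}, the arcs $c^\pm$ are bounded in $C^\infty$ and their speeds are bounded below.

Next we bound the derivatives of $\Psi$ of order at least three. Let $0\le i<j^+$ and $u=j^+-i$. By \eqref{good1} and Lemma~\ref{arcs}, we have $|\dot z_i|\ge ce^{-(\lambda+\gamma)u}$, and
\[
|z_i^{(s)}|+|z_i^{(s+1)}|/|\dot z_i|\le C_se^{-s(\lambda-5\gamma)u}\qquad(s\ge1).
\]
Since $b_g$ is homogeneous of degree $-2$, the chain rule gives
\[
\Big|\frac{d^s}{d\sigma^s}b_g(\dot z_i)\Big|\le C_se^{(2\lambda+2\gamma-s(\lambda-5\gamma))u}.
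\]
For $s\ge3$ this is summable in $u$. The same holds in backward time. So $\Psi^{(s)}$ is bounded for each $s\ge3$.

Let $E'$ be the set of $\sigma$ with $\theta_*+\ell\sigma\in E_k\cap\Delta$. A point of $E'$ has its own pair of good times at level $k$. Since $|\dot c^\pm(\sigma)|$ is comparable to $1$, inequality \eqref{good1} shows that these times are within a bounded distance of $j^\pm$. Hence, for $\sigma\in E'$,
\begin{equation}\label{future}
c^\pm(\sigma)\in\bigcup_{|i|\le C}g^iU,\qquad|Dg^{\pm i}\dot c^\pm(\sigma)|\ge ce^{(\lambda-\gamma)i}\quad(0\le i\le n-j^\pm).
\end{equation}
By \eqref{Vline} and the cocycle identity, we have on $E'$
\begin{equation}\label{approx}
b_{g^{n-j^+}}(\dot c^+)-b_{g^{-(n-j^-)}}(\dot c^-)-\Psi=O\big(\ell^{-2}e^{-2(\lambda-\beta_0)n}\big)\longrightarrow0 .
\end{equation}
By \eqref{future}, the first two terms are sums dominated by a fixed geometric series. So $\Psi$ is bounded on $E'$. The set $E'$ contains three points at definite distances from each other, and $\Psi'''$ is bounded. Hence $\Psi$ is bounded in $C^\infty$.

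Pass to a subsequence along which $c^\pm$ and $\Psi$ converge in $C^\infty$ and $\overline{E'}$ converges in the Hausdorff metric. Every neighborhood of the limit set eventually contains all the rescaled subintervals that meet $E'$. So the limit set has length at least $1/16$. On it, \eqref{future} shows that $c^\pm(\sigma)\in\bigcup_if^i\cK\subset\Omega$, that $\dot c^+\notin E^s$, and that $\dot c^-\notin E^u$. By dominated convergence, \eqref{approx} becomes \eqref{mireq}. This is a mirror over $\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cancel}]
Split the levels into residue classes modulo $T$. Each class has at least $cn$ elements. By Lemma~\ref{porous}, an intersection of $s$ sets $E_k$ from one class has length at most $16^{-s}$. Every $\theta\in E$ lies in $E_k$ for at least half of the levels of some class. A class with $s$ elements therefore contributes at most $2^s16^{-s/2}=2^{-s}$. So $E$ has length at most $T2^{-cn}$.
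\end{proof}

\section{Absence of mirrors for typical profiles}\label{sec:typ}

In this section we prove Proposition~\ref{typical}. On a short interval a mirror is described, to high precision, by a bounded number of Taylor coefficients. On the other hand, \eqref{mireq} imposes as many independent conditions on the profile as we wish. The conditions are nondegenerate because a stronger shear moves the stable and unstable lines in opposite senses.

Choose a smooth nondecreasing function $h$ with $h(s)=s$ for $|s|\le1$ and $h'(s)=0$ for $|s|\ge2$. Choose a smooth function $\varsigma\ge0$ supported in $[-1,1]$ and equal to $1$ near $0$. Put $\rho_n=\exp(-n^{2/3})$. For $y\in\rho_n\Z\cap[\epsilon/4,3\epsilon/4]$ define the \emph{bump}
\[
\psi_{n,y}(I)=\rho_n\,h\Big(\frac{I-y}{\rho_n}\Big)\,\varsigma\Big(\frac{I-y}{\sqrt{\rho_n}}\Big).
\]
It is supported within $\sqrt{\rho_n}$ of $y$. For large $n$ it satisfies
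\begin{equation}\label{bump}
|\psi_{n,y}|\le C\rho_n,\quad -C\sqrt{\rho_n}\le\psi_{n,y}'\le C,\quad\psi'_{n,y}=1\text{ on }[y-\rho_n,y+\rho_n].
\end{equation}
Given $r\in\cP$, replace $r_1$ by
\[
r_1+\sum_{n\ge n_0}\sum_y\xi_{n,y}\exp(-n^{3/4})\,\psi_{n,y},
\]
where the $\xi_{n,y}$ are independent and uniform in $[-1,1]$. The series converges in $C^\infty$, uniformly in $\xi$. For large $n_0$ it is as small as we wish, and the result is a profile.

It suffices to treat one Penner word $f=f_\xi$ on $X$, with exponent $\lambda=\lambda(\xi)$. After a cyclic permutation of the word, which is a smooth conjugacy, the first letter applied is $\tau_1^{-1}$. We use the flat metric and a fixed finite atlas of flat charts. The vector $\be$ is the horizontal unit vector.

\begin{defi}\label{exc}
Fix $\lambda_0,C_0>0$ and put $\nu=4000$. We call $\xi$ \emph{$n$-exceptional} if $\lambda_0\le\lambda\le1.01\lambda_0$ and there exist
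\begin{itemize}
\item a number $\ell=2^{-k}\in[e^{-\lambda n/9},e^{-\lambda n/30}]$,
\item arcs $c^\pm$, each in one chart, and a function $\Psi$, all defined on $[0,\ell]$ and with $C^{100}$ norm at most $C_0$,
\item points $\sigma_1,\dots,\sigma_\nu\in[0,\ell]\cap\ell n^{-6}\Z$ and bumps $\psi_{n,y_1},\dots,\psi_{n,y_\nu}$,
\end{itemize}
with the following properties. Put $K=e^{\lambda n/1000}$, $t_\alpha^\pm=\dot c^\pm(\sigma_\alpha)$, and $\Phi_\alpha=b_{f^n}(t^+_\alpha)-b_{f^{-n}}(t_\alpha^-)$.
\begin{itemize}
\item[(E1)] Along the orbit of $t_\alpha^\pm$ under $f^{\pm1}$, we have $e^{a(i,j)}\le Ke^{\lambda|i-j|}$ and $|Df^{\pm i}t_\alpha^\pm|\ge K^{-1}e^{\lambda i}$ for $0\le i,j\le n$.
\item[(E2)] $|\Phi_\alpha-\Psi(\sigma_\alpha)|\le Ke^{-2\lambda n}$.
\item[(E3)] With the vectors $t_\alpha^\pm$ held fixed, the matrix $(\partial\Phi_\alpha/\partial\xi_{n,y_{\alpha'}})$ is diagonal, and its diagonal entries are at least $e^{-\lambda n/4}$ in absolute value.
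\end{itemize}
\end{defi}

\begin{lem}\label{forces}
If $X$ is not mirror-free for $f_\xi$, then for some rational $\lambda_0,C_0$ the point $\xi$ is $n$-exceptional for all large $n$.
\end{lem}

\begin{lem}\label{rare}
For fixed $\lambda_0,C_0$, the probability that $\xi$ is $n$-exceptional tends to zero as $n\to\infty$.
\end{lem}

Proposition~\ref{typical} follows from these two lemmas, since there are countably many pairs $(\lambda_0,C_0)$ and countably many words.

\subsection{Proof of Lemma~\ref{forces}}

Here constants may depend on $\xi$ and on the mirror, but not on $n$. By Proposition~\ref{ergodic}, there is a set $\cZ\subset A_1\cap\{\epsilon/3<I<2\epsilon/3\}$ of positive area on which the slopes of $E^u$ and $E^s$ lie in a compact subset of $\R\setminus\{0\}$. Let $\Omega$ be the set of regular points with exponent $\lambda$ that satisfy Birkhoff's theorem, in both directions of time, for $1_\cZ$ and for all the functions $(a_{\pm q}/q-\lambda)_+$. The means of the latter functions tend to zero as $q\to\infty$.

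By assumption there is a mirror $(c^\pm,\Psi)$ over $\Omega$. Shrink its parameter set to a compact set $E$ of positive length, interior to the domain, on which each of these limits is uniform. We may also assume that each arc lies in one chart. Finally we may assume that, uniformly on $E$, $\frac1i\log|Df^{\pm i}\dot c^\pm|\to\lambda$ and the angle between $Df^i\dot c^+$ and $E^u$ tends to zero.

For large $n$, every $\sigma\in E$ then satisfies (E1), by \eqref{subadd} with $q$ large. It also satisfies (E2), by \eqref{mireq} and the bound $|b_{f^{\pm1}}(t)|\le C|t|^{-2}$ on the tails of the series. It remains to choose the points and bumps so that (E3) holds.

\smallskip
\noindent\emph{Step 1: matched good times.}
For $\sigma\in E$, there are at least $cn$ times $j^+\in[n/20,n/10]$ with $f^{j^+}c^+(\sigma)\in\cZ$. To each of them associate the first time $j^-$ at which $|Df^{-j^-}\dot c^-|\ge|Df^{j^+}\dot c^+|$. Then $j^-\le n/5$. By \eqref{shears}, from the first of these visits on, the $\ell^1$ norm of $Df^i\dot c^+$ never decreases, and each visit multiplies it by at least $1+c$. So the map $j^+\mapsto j^-$ is at most $C$-to-one. These constants do not depend on $q$. By Lemma~\ref{pliss} with $q$ large, we can choose $j^+$ so that both $j^+$ and $j^-$ are good.

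Choose $\ell=2^{-k}$ so that $\ell|Df^{j^+}\dot c^+|$ lies between $\kappa'$ and $2\kappa'$, for a small constant $\kappa'$. Then $\ell$ is in the range required by Definition~\ref{exc}, and Lemma~\ref{arcs} applies at both times with a small $\eta$.

There are $O(n^3)$ triples $(j^+,j^-,k)$. So for one triple, the corresponding part of $E$ has density at least $n^{-4}$ in some interval of length $\ell$. By averaging, some translate of the grid $\ell n^{-6}\Z$ contains at least $n^2$ of its points in this interval. We call these points \emph{samples}, and shift the parameter so that the first sample is $0$.

\smallskip
\noindent\emph{Step 2: separating the samples.}
The \emph{values} of a sample $\sigma$ are the numbers $|I|$ at the points of $A_1$ to which $\tau_1^{\mp1}$ is applied in the course of computing $f^{\pm n}c^\pm(\sigma)$. There are $O(n)$ values. One of them is the \emph{target} $I(f^{j^+}c^+(\sigma))$.

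By Lemma~\ref{arcs} and the choice of $\cZ$, the function $I\circ f^{j^+}\circ c^+$ has derivative at least $c/\ell$ in absolute value on $[0,\ell]$. So distinct targets are at least $cn^{-6}$ apart. Join two samples if a value of one is within $n^{-7}$ of the target of the other. This graph has at least $n^2$ vertices and average degree $O(n)$. For large $n$ it has $\nu$ pairwise nonadjacent vertices $\sigma_1,\dots,\sigma_\nu$.

Choose $y_\alpha$ within $\rho_n$ of the target of $\sigma_\alpha$. The support of $\psi_{n,y_\alpha}$ contains no value of the other chosen samples, so the matrix in (E3) is diagonal. For $i\le j^\pm-\sqrt n$, Lemma~\ref{arcs} shows that the arc $f^{\pm i}c^\pm([0,\ell])$ has length at most $Ce^{-\lambda\sqrt n/2}$. At these early times the orbits of all samples are thus much closer than $n^{-7}$. So the support contains no early value of $\sigma_\alpha$ either.

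\smallskip
\noindent\emph{Step 3: the diagonal entries.}
Fix $\alpha$ and write $\psi=\psi_{n,y_\alpha}$. Multiply $t_\alpha^\pm$ by $\ell$. This multiplies $\Phi_\alpha$ by $\ell^{-2}$, and makes the iterates at the times $j^\pm$ have length comparable to $1$. We show that the derivative of the rescaled $\Phi_\alpha$, when $r_1$ varies in the direction $-\psi$, is at least $c>0$. This gives (E3), since $c\,\ell^2\exp(-n^{3/4})\ge e^{-\lambda n/4}$.

Consider the forward orbit. Write $x_i,t_i$ for its points and vectors, and $j=j^+$. The derivative is a sum over the applications of $\tau_1^{-1}$, and by Step 2 only times $u\ge j-\sqrt n$ contribute. Each application has two effects. It displaces the point by $\pm\psi(|I|)\be$, and it inserts the infinitesimal shear $v\mapsto\psi'(|I|)\,\omega(\be,v)\be$ in the derivative.

By \eqref{good1} and \eqref{good2}, a unit displacement at such a time produces, for $i>u$, first variations
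\begin{align*}
|x_i'|&\le e^{\lambda(i-j)+\gamma|i-j|+C\sqrt n},\\
|t_i'|&\le C\sum_{u\le l<i}e^{a(l+1,i)}|x_l'||t_l|\le e^{2\lambda(i-j)+3\gamma|i-j|+C\sqrt n},
\end{align*}
where $|x_u'|$ is read as $1$. The variation of $b_f(t_i)$ is at most
\[
C|t_i|^{-2}|x_i'|+C|t_i|^{-3}|t_i'|\le e^{-\lambda(i-j)+6\gamma|i-j|+C\sqrt n}.
\]
So the displacements contribute $O(n\rho_ne^{C\sqrt n})=o(1)$ in total.

For the shears, put $A=Df^n(x_0)$ and $b=b_{f^n}(t_0)=\langle At_0^\perp,At_0\rangle/|At_0|^2$. The vector $w_0=t_0^\perp-bt_0$ satisfies $Aw_0=t_n^\perp$. A variation $A'$ of $A$ changes $b$ by
\[
\big(\langle A'w_0,t_n\rangle+\langle t_n^\perp,A't_0\rangle\big)/|t_n|^2 .
\]
Let $t,w$ be the images of $t_0,w_0$ at the point where the shear is inserted. Then $\be=\omega(\be,w)t-\omega(\be,t)w$, and the change in $b$ equals
\begin{equation}\label{positive}
\psi'(|I|)\Big(\omega(\be,w)^2-\omega(\be,t)^2|t_n|^{-4}\Big).
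\end{equation}
On the backward orbit the shear has the opposite sign, and $b_{f^{-n}}$ enters $\Phi_\alpha$ with the opposite sign. So its contributions to $\Phi_\alpha$ have the same form \eqref{positive}. Its displacements are estimated as above.

By \eqref{good1}, the second term in \eqref{positive} is exponentially small in $n$. At time $u$ we have $w=t_u^\perp-b_{f^{n-u}}(t_u)t_u$, so \eqref{good1} also gives $|w|\le e^{C\sqrt n}$ for $u\ge j-\sqrt n$. By \eqref{bump}, the terms with $\psi'<0$ contribute $O(n\sqrt{\rho_n}\,e^{C\sqrt n})=o(1)$. All the remaining first terms are nonnegative.

At the target we have $\psi'=1$. There $w$ is within $o(1)$ of the stable vector $t_j^\perp-\phi^+(t_j)t_j$. This vector has length at least $c$, and its slope is bounded away from zero because $x_j\in\cZ$. So the target contributes at least $c$. \qed

\subsection{Proof of Lemma~\ref{rare}}

The \emph{type} of a configuration in Definition~\ref{exc} consists of the charts, $\ell$, the $\sigma_\alpha$, the $y_\alpha$, and the Taylor coefficients of $c^\pm$ and $\Psi$ at $0$ of order less than $100$, rounded to multiples of $e^{-3\lambda_0n}$. There are $500$ coefficients, and $e^{o(n)}$ choices for the other data. So for large $n$ there are at most $e^{1501\lambda_0n}$ types. Since $\ell^{99}\le e^{-3\lambda_0n}$, two configurations of the same type have the same $c^\pm(\sigma_\alpha)$, $t_\alpha^\pm$ and $\Psi(\sigma_\alpha)$ up to $e^{-2\lambda_0n}$.

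Fix a type. The set of $\xi$ admitting a configuration of this type is a projection of a Borel set, so it is measurable. Freeze all coordinates of $\xi$ except the $\nu$ coordinates $\xi_{n,y_\alpha}$. Suppose that $\xi$ and $\tilde\xi$ both belong to the set, and differ by at most $e^{-1.1\lambda_0n}$ in each coordinate. Let $\lambda$ and $K$ be those of $\xi$.

Apply Lemma~\ref{deriv} to $(x,\xi)\mapsto(f_\xi^{\pm1}x,\xi)$ along the orbits in (E1). We take $\gamma=0$, the constant $CK$ in place of $K$, and $w$ a multiple $cK^{-2}e^{-\lambda n}$ of the identity. On the ball of that radius, the $k$-th derivative of the $i$-th iterate is at most $C_kK^{2k}e^{k\lambda i}$.

Regard $t_i=Df_\xi^{\pm i}t$ as a function of the initial point, the initial vector and $\xi$. Its $k$-th derivative is at most $C_kK^{2k+2}e^{(k+1)\lambda i}$. So on the ball of radius $K^{-6}e^{-\lambda n}$ we still have $|t_i|\ge\frac12K^{-1}e^{\lambda i}$. There the first two derivatives of $b_{f_\xi^{\pm1}}(t_i)$ are at most
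\[
C|t_i|^{-2}(K^5e^{\lambda i})^2\le CK^{12}.
\]
Hence the first two derivatives of $\Phi_\alpha$ are at most $K^{13}$ on this ball.

The ball contains the data of the configuration of $\tilde\xi$. Taylor's formula, (E3), and (E2) for both configurations give
\[
e^{-\lambda n/4}|\xi_{n,y_\alpha}-\tilde\xi_{n,y_\alpha}|\le CK^{13}e^{-2\lambda_0n}.
\]
So $\xi$ and $\tilde\xi$ in fact differ by at most $e^{-1.6\lambda_0n}$ in each coordinate. Cut $[-1,1]^\nu$ into cubes of side about $e^{-1.1\lambda_0n}$ and use Fubini's theorem. Each type has probability at most $Ce^{-\nu\lambda_0n/2}=Ce^{-2000\lambda_0n}$. Summing over the types proves the lemma. \qed

\section{Remarks on the remaining cases}\label{sec:rem}

Theorem~\ref{main} does not assert positive entropy for every choice of profiles. If $m=2$ and $r_1=r_2$, the quarter turn of $X$ conjugates $\tau_1^{-k}\tau_2^k$ to its inverse. So mirrors exist, and Theorem~\ref{cont} does not apply. By Proposition~\ref{typical}, an arbitrarily small change of $r_1$ removes them.

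The absence of mirrors is sufficient for continuity but not necessary. The cat map has constant stable and unstable line fields, and hence has mirrors. Its exponent is continuous because it is Anosov.

Finally, the products in Theorem~\ref{main} preserve the angular momentum, so they are not ergodic on their supports. Our argument uses this symmetry to pass to surfaces. It does not cover perturbations that break the symmetry, or plumbings along trees with a branching vertex.

\appendix

\section{Facts from Pesin theory}\label{app:pesin}

We use the following classical results for a smooth volume-preserving diffeomorphism of a closed manifold; see \cite{BP}. They also apply to compactly supported maps, by doubling a compact neighborhood of the support.

\begin{itemize}
\item[(P1)] The metric entropy of the volume is the integral of the sum of the positive Lyapunov exponents.
\item[(P2)] On a surface, almost every point with a positive exponent has stable and unstable curves tangent to $E^s$ and $E^u$. These families are absolutely continuous. In particular, a null set meets almost every such curve in a set of zero length.
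\item[(P3)] After a null set is discarded, two such points belong to the same ergodic component whenever an iterate of the unstable curve of one meets an iterate of the stable curve of the other transversely. This is the Hopf argument, based on (P2).
\end{itemize}

\section{Proof of Lemma~\ref{deriv}}\label{app:der}

Let $N_i=F_i-DF_i(0)$. Variation of constants gives
\begin{equation}\label{voc}
z_j=DF_{0,j}(0)w\sigma+(\mathcal LN(z))_j,\qquad(\mathcal Ly)_j=\sum_{i<j}DF_{i+1,j}(0)y_i,
\end{equation}
where $N(z)_i=N_i(z_i)$. For a sequence $y$ put $\|y\|_\kappa=K\max_je^{\kappa(n-j)}|y_j|$. Summing a geometric series, we get
\[
\|\mathcal Ly\|_{\kappa-\gamma}\le CK\|y\|_\kappa\qquad(\kappa\ge3\lambda/2).
\]
Termwise products satisfy $\|yy'\|_{\kappa+\kappa'}\le K^{-1}\|y\|_\kappa\|y'\|_{\kappa'}$. Put $\kappa_k=k(\lambda-2\gamma)+\gamma$, so that $\kappa_1=\lambda-\gamma$ and $\kappa_k+\kappa_l-\gamma=\kappa_{k+l}$.

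We have $|N_i(z)|\le C|z|^2$ and $\|DN_i(z)\|\le C|z|$. If $c$ is small, induction on $j$ in \eqref{voc} gives $\|z\|_{\kappa_1}\le c+C(2c)^2\le2c$. In particular the orbit is defined. Differentiating \eqref{voc} $k$ times gives
\[
\|D^kz\|_{\kappa_k}\le c+Cc\,\|D^kz\|_{\kappa_k}+C_k\sum_{\substack{l_1+\dots+l_s=k\\ s\ge2,\ l_i\ge1}}\ \prod_{i=1}^s\|D^{l_i}z\|_{\kappa_{l_i}} .
\]
The constant $C$ does not depend on $k$. No factor $K$ remains, since every nonlinear term has at least two factors. Take $Cc\le1/2$. Induction on $k$ then bounds $\|D^kz\|_{\kappa_k}$ independently of $n$ and $K$, which proves the lemma. \qed

\end{document}
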